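\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\def\D{{\bf D}}
\def\T{{\bf T}}
\def\U{{\mathcal U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]

\begin{document}

\title[The nonlinear Hille--Yosida theorem in superreflexive spaces]{Vanishing stage duration and the nonlinear Hille--Yosida theorem in superreflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a superreflexive Banach space, whatever its norm, every strongly continuous semigroup of nonexpansive maps on a closed convex set is generated by an accretive operator through the Crandall--Liggett formula. In particular its infinitesimal generator is densely defined, so that K\=omura's theorem holds in all uniformly convex spaces. We also show that the semigroups generated by $m$-accretive operators are exactly those acting on nonexpansive retracts. Earlier infinite dimensional results required a smooth norm. The resolvent is constructed as a discounted value, using operators that mix many widely separated stage durations.
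\end{abstract}

\maketitle

\section{Introduction}

The theorem of Crandall and Liggett \cite{CL1} associates to an accretive operator $A$ on a Banach space, under a range condition, the semigroup of nonexpansive maps $S_t=\lim_n (Id+\frac tn A)^{-n}$. This is one half of a nonlinear Hille--Yosida theorem. The other half is a classical problem, stated with its history in \cite{HJ}: \emph{is every strongly continuous semigroup of nonexpansive maps on a closed convex set of this form?}

The answer is positive in Hilbert spaces (K\=omura \cite{Ko}, see also \cite{CP}), in finite dimension (Crandall and Liggett \cite{CL1,CL2}), in uniformly smooth spaces (Baillon \cite{Ba}) and in reflexive spaces with a uniformly G\^ateaux differentiable norm (Reich \cite{R1,R2}). In infinite dimension all these results use the differentiability of the norm for which the maps are nonexpansive, and renorming does not help since it destroys nonexpansiveness. To our knowledge the problem has remained open for uniformly convex spaces, and even for equivalent norms on a Hilbert space.

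We solve it for every norm on every superreflexive space. The starting point is the work of Sorin and Vigeral \cite{SV} on stochastic games with varying stage duration. They attach to each duration $h$ the nonexpansive operator $(1-h)Id+h\T$ and a discounted version of it. Using only nonexpansiveness, they compare compositions of such operators and prove that the discounted fixed points converge as $h$ vanishes.

In \cite{SV} the generator $\T-Id$ is given. Here we only know the operator $S_h$ describing a stage of duration $h$, and the generator has to be recovered from the discounted fixed points. These may fail to converge, already in dimension three \cite{CL2}, and in infinite dimension there is no evident compactness. We therefore interpolate between operators with $N$ very different durations, in such a way that each duration has an influence of order $1/N$ on the outcome. A concentration phenomenon due to Kalton and Randrianarivony \cite{KR} then shows that weak limits are almost norm limits.\\

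Section 2 contains the definitions and the statement of the results.\\
Section 3 introduces a class of discounted operators with a given stage duration, and Section 4 gives the concentration estimate.\\
Section 5 is the core of the paper: it constructs discounted values with vanishing duration.\\
These values define the generator in Section 6, and the possible domains are identified in Section 7.\\
Section 8 discusses related work and what remains open.

\section{Semigroups and generators}

Let $(X,\|\cdot\|)$ be a nonzero real Banach space. A \emph{semigroup} on a nonempty closed set $C\subset X$ is a family $(S_t)_{t\ge0}$ of nonexpansive maps from $C$ to itself such that $S_0=Id$, $S_{t+s}=S_tS_s$, and $t\mapsto S_tz$ is continuous for each $z\in C$. Its \emph{infinitesimal generator} is the map $z\mapsto\lim_{h\downarrow0}(S_hz-z)/h$, defined where this limit exists in norm.

An operator $A\subset X\times X$, with domain $D(A)$ and range $R(A)$, is \emph{accretive} if
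$$
\|w-w'\|\le\|w-w'+r(v-v')\|\qquad \forall (w,v),(w',v')\in A,\ \forall r>0 .
$$
Then $J_r=(Id+rA)^{-1}$ is a nonexpansive map from $R(Id+rA)$ to $D(A)$. The operator is \emph{$m$-accretive} if moreover $R(Id+rA)=X$ for all $r>0$.

\begin{defi}
An accretive operator $A$ generates the semigroup $S$ on $C$ if $\overline{D(A)}=C\subset R(Id+rA)$ for all $r>0$, and $S_tz=\lim_n J_{t/n}^{\,n}z$ for all $z\in C$ and $t>0$.
\end{defi}

Whenever $\overline{D(A)}\subset R(Id+rA)$ for all $r>0$, the identity $z=J_r(z+rv)$ gives
\begin{equation}\label{J}
\|J_rz-z\|\le r\|v\|\qquad\forall (z,v)\in A,
\end{equation}
hence $J_rz\to z$ as $r\to0$ for every $z\in\overline{D(A)}$.

A norm $|\cdot|$ on $X$ is \emph{asymptotically uniformly smooth} if
$$
\bar\rho(t)=\sup_{|x|=1}\ \inf_{Y}\ \sup_{y\in Y,\,|y|\le t}|x+y|-1
$$
is $o(t)$ as $t\to0$, where $Y$ ranges over the closed subspaces of finite codimension. Throughout the paper $E$ is a nonempty closed convex subset of $X$, and we make the following assumption.

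\medskip
\noindent{\bf (H)} \emph{$X$ admits an equivalent asymptotically uniformly smooth norm, and the bounded closed convex subsets of $E$ are weakly compact.}
\medskip

A uniformly smooth norm is asymptotically uniformly smooth: take for $Y$ the kernel of the functional norming $x$. By Enflo's theorem \cite{En}, a superreflexive space has an equivalent uniformly smooth norm. Thus (H) holds for every $E$ when $X$ is superreflexive, in particular when it is uniformly convex. Nonexpansiveness and accretivity always refer to the original norm $\|\cdot\|$.

\begin{thm}\label{main}
Assume (H), and let $S$ be a semigroup on a nonempty closed set $C\subset E$. The following are equivalent:

i) there is a nonexpansive retraction from $E$ onto $C$;

ii) $S$ is generated by an accretive operator $A$ with $E\subset R(Id+rA)$ for all $r>0$.
\end{thm}

\begin{cor}\label{cor}
Let $X$ be superreflexive and let $S$ be a semigroup on a nonempty closed set $C\subset X$.

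a) If $C$ is convex, $S$ is generated by an accretive operator.

b) $S$ is generated by an $m$-accretive operator if and only if $C$ is a nonexpansive retract of $X$.

c) If $C$ is convex or is a nonexpansive retract of $X$, the infinitesimal generator of $S$ is defined on a dense subset of $C$, and no other semigroup on $C$ has the same infinitesimal generator.
\end{cor}

\section{Discounted operators with varying stage duration}

In Sections 3, 5 and 6 we assume i) and call $P$ the retraction. We extend $S_t$ to $E$ as $S_tP$, keeping the same notation. The extended maps are nonexpansive, satisfy $S_{t+s}=S_tS_s$ and have continuous orbits; the only change is that $S_0=P$. The main case is $E=C$, $P=Id$.

\subsection{Schemes}$ $\\
Stage durations are taken in $\Theta=\{1,\frac12,\frac14,\dots\}$. A \emph{parameter} is a pair $\xi=(x,\lambda)$ made of a point $x\in E$ and a discount rate $\lambda>0$. Put
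$$
g_\xi(z)=\lambda(x-z),\qquad \D^h_\xi z=(1-e^{-\lambda h})\,x+e^{-\lambda h}S_hz .
$$
The map $\D^h_\xi$ is the analogue of the discounted one stage operator of \cite[Section 5.3]{SV}. We need a larger class of operators, closed under iteration and averaging. For $g:E\to X$ continuous, write
$$
[g](h,z)=\max_{0\le s\le h}\|g(S_sz)\| .
$$
Note that $[g](h,z)\to\|g(z)\|$ as $h\to0$ when $z\in C$.

\begin{defi}
A scheme of duration $h\in\Theta$ is a family $\Psi=(\Psi_\xi)$ of maps from $E$ to $E$, indexed by all the parameters, such that for all $\xi=(x,\lambda)$, $\xi'=(x',\lambda')$ and $z,z'\in E$,
\begin{align}
\|\Psi_\xi z-\Psi_\xi z'\|&\le e^{-\lambda h}\|z-z'\|,\label{a}\\
\|\Psi_\xi z-S_hz\|&\le h\,[g_\xi](h,z),\label{b}
\end{align}
and, whenever $\lambda h\le1$,
\begin{equation}\label{c}
\|\Psi_\xi z-\Psi_{\xi'}z\|\le h\,[g_\xi-g_{\xi'}](h,z)+|\lambda-\lambda'|\,h^2\,[g_\xi](h,z).
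\end{equation}
\end{defi}

\begin{lem}\label{basic}
$\D^h=(\D^h_\xi)$ is a scheme of duration $h$.
\end{lem}

\begin{proof}
Inequality \eqref{a} is clear. Let $u=S_hz$ and $\alpha=\int_0^he^{-\lambda s}ds\le h$. Then $\D^h_\xi z=u+\alpha g_\xi(u)$, which gives \eqref{b}. With $\alpha'$ defined from $\lambda'$ in the same way,
$$
\D^h_\xi z-\D^h_{\xi'}z=\alpha'(g_\xi-g_{\xi'})(u)+(\alpha-\alpha')g_\xi(u),
$$
and \eqref{c} follows from $|\alpha-\alpha'|\le|\lambda-\lambda'|h^2$.
\end{proof}

\subsection{Operations on schemes}$ $\\
All operations are performed separately for each parameter.

\begin{pro}\label{oper}
1) The set of schemes of duration $h$ is convex, and compact for pointwise weak convergence.

2) If $\Psi$ is a scheme of duration $h$ and $t\in\Theta$, $t\ge h$, then the iterate $\Psi^{t/h}$ is a scheme of duration $t$.
\end{pro}

\begin{proof}
1) The right hand sides of \eqref{a}--\eqref{c} do not depend on $\Psi$, and the norm is convex and weakly lower semicontinuous. By \eqref{b} and (H), each $\Psi_\xi z$ stays in a weakly compact subset of $E$, so Tychonoff's theorem applies.

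2) It is enough to treat $t=2h$. Inequality \eqref{a} is clear. Let $G=[g_\xi](2h,z)$ and $u=\Psi_\xi z$, so that $\|u-S_hz\|\le hG$. Then
$$
\|\Psi_\xi u-S_{2h}z\|\le\|u-S_hz\|+\|\Psi_\xi S_hz-S_hS_hz\|\le2hG,
$$
which is \eqref{b}. Assume now $2\lambda h\le1$, and let $\kappa=|\lambda-\lambda'|$ and $G'=[g_\xi-g_{\xi'}](2h,z)$. One has $\|S_su-S_{s+h}z\|\le hG$ for all $s\ge0$. Since $g_\xi$ is $\lambda$-Lipschitz and $g_\xi-g_{\xi'}$ is $\kappa$-Lipschitz,
$$
[g_\xi](h,u)\le 2G,\qquad [g_\xi-g_{\xi'}](h,u)\le G'+\kappa hG .
$$
Applying \eqref{c} at $u$ and at $z$,
\begin{align*}
\|\Psi_\xi^2z-\Psi_{\xi'}^2z\|&\le\|\Psi_\xi u-\Psi_{\xi'}u\|+\|\Psi_\xi z-\Psi_{\xi'}z\|\\
&\le (hG'+3\kappa h^2G)+(hG'+\kappa h^2G)=2hG'+\kappa(2h)^2G .\qedhere
\end{align*}
\end{proof}

\subsection{Stable families}$ $\\
Let $K=(K_\xi)$ be a family of nonempty bounded closed convex subsets of $E$. A scheme $\Psi$ \emph{preserves} $K$ if $\Psi_\xi(K_\xi)\subset K_\xi$ for all $\xi$. This property passes to convex combinations, pointwise weak limits and iterates.

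\begin{defi}
The family $K$ is stable if, for every $h\in\Theta$, some scheme of duration $h$ preserves it.
\end{defi}

For $\xi=(x,\lambda)$ let $m_\xi=\max_{0\le s\le1/\lambda}\|S_sx-x\|$.

\begin{pro}\label{init}
There is a stable family $K^0$ such that $\|z-x\|\le4m_\xi$ for all $\xi=(x,\lambda)$ and $z\in K^0_\xi$.
\end{pro}

\begin{proof}
Fix $\xi$, write $m=m_\xi$, $r=1/\lambda$, and consider the continuous convex function
$$
p(z)=\frac1r\int_0^r\|z-S_sx\|\,ds .
$$
It differs from $\|z-x\|$ by at most $m$. Hence $K^0_\xi=\{z\in E: p(z)\le3m\}$ is closed and convex, contains $x$, and lies within distance $4m$ of $x$.

Let $0<h\le r$. One has $\|S_hz-S_sx\|\le\|z-x\|+m$ for $s\le h$, and $\|S_hz-S_sx\|\le\|z-S_{s-h}x\|$ for $s\ge h$. Therefore
$$
r\,p(S_hz)\le h(\|z-x\|+m)+r\,p(z)-\int_{r-h}^r\|z-S_sx\|\,ds\le r\,p(z)+2mh .
$$
By iteration, $p(S_hz)\le p(z)+2m\lambda h$ for all $h>0$. For $z\in K^0_\xi$, convexity now gives
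$$
p(\D^h_\xi z)\le(1-e^{-\lambda h})m+e^{-\lambda h}(3m+2m\lambda h)=m+2m(1+\lambda h)e^{-\lambda h}\le3m .
$$
Thus $\D^h$ preserves $K^0$.
\end{proof}

Since $K^0_\xi$ is bounded, $L_\xi=\sup_{z\in K^0_\xi}[g_\xi](1,z)$ is finite. By \eqref{b}, every scheme $\Psi$ of duration $h$ satisfies
\begin{equation}\label{L}
\|\Psi_\xi z-S_hz\|\le L_\xi\,h\qquad\forall z\in K^0_\xi .
\end{equation}

\section{Iterated limits and concentration}

Fix a free ultrafilter $\U$ on $\Theta$, so that $h\to0$ along $\U$. For a bounded function $F$ of $(h_1,\dots,h_N)\in\Theta^N$, with values in $\mathbb R$ or in $E$, put
$$
\Lim F=\lim_{h_1\to\U}\ \lim_{h_2\to\U}\cdots\lim_{h_N\to\U}F(h_1,\dots,h_N).
$$
Limits in $E$ are weak limits, and they exist by (H). The operation $\Lim$ is the limit along the product ultrafilter on $\Theta^N$. It is enough that $F$ be defined for $t\ge h_1>\dots>h_N$, for some $t>0$.

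The next statement is a version of the concentration inequality of Kalton and Randrianarivony \cite{KR}; see also \cite[Section 4]{BLS} for a similar decomposition into increments. We prove it in the form needed here.

\begin{pro}\label{conc}
For every $\eps>0$ there is an integer $N=N(\eps)$ with the following property. Let $c\ge0$ and let $F,F_1,\dots,F_N$ be bounded $E$-valued functions of $(h_1,\dots,h_N)$. Assume that, for each $i$, $F_i$ does not depend on $h_i$ and $\Lim\|F-F_i\|\le c/N$. Then
$$
\Lim\|F-\Lim F\|\le\eps c .
$$
\end{pro}

\begin{proof}
Let $|\cdot|$ be asymptotically uniformly smooth, with $|\cdot|\le\|\cdot\|\le b\,|\cdot|$. We first check that if $d_h\to0$ weakly along $\U$, $\lim_\U|d_h|\le\tau$ and $|x|\le r$, where $r,\tau>0$, then
\begin{equation}\label{aus}
\lim_{h\to\U}|x+d_h|\le r+r\bar\rho(\tau/r).
\end{equation}
If $Y$ is closed and of finite codimension, the image of $d_h$ in $X/Y$ tends to $0$ in norm. So there are $y_h\in Y$ with $|y_h|\le\tau$ and $|y_h-d_h|\to0$. This gives \eqref{aus} for $|x|=r$. The case $|x|<r$ follows because the left hand side is convex in $x$.

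Let $\eta=\eps/(4b)$ and choose $N$ such that $\bar\rho(t)<\eta t$ for $0<t\le3/(N\eta)$. We may assume $c>0$. Define
$$
M_i(h_1,\dots,h_i)=\lim_{h_{i+1}\to\U}\cdots\lim_{h_N\to\U}F,\qquad d_i=M_i-M_{i-1}.
$$
Then $M_0=\Lim F$, $M_N=F$, and $d_i\to0$ weakly as $h_i\to\U$. Let $G_i$ be obtained from $F_i$ as $M_i$ is from $F$. It depends only on $h_1,\dots,h_{i-1}$. By weak lower semicontinuity of the norm, both $\Lim\|M_i-G_i\|$ and $\Lim\|M_{i-1}-G_i\|$ are at most $\Lim\|F-F_i\|$. Hence $\Lim|d_i|\le 2c/N<\tau$, where $\tau=3c/N$.

Let $r_i=\eta(c+i\tau)$. We claim that $\Lim|M_i-M_0|<r_i$. This is clear for $i=0$. Suppose that it holds for $i-1$. Then for all $(h_1,\dots,h_{i-1})$ in some set of the product ultrafilter, $|M_{i-1}-M_0|\le r_{i-1}$ and $\lim_{h_i\to\U}|d_i|\le\tau$. Since $\tau/r_{i-1}\le3/(N\eta)$, inequality \eqref{aus} yields
$$
\Lim|M_i-M_0|\le r_{i-1}+r_{i-1}\bar\rho(\tau/r_{i-1})<r_{i-1}+\eta\tau=r_i .
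$$
For $i=N$ we get $\Lim\|F-M_0\|\le b\,r_N=\eps c$.
\end{proof}

\section{Discounted values}

\subsection{Mixing stage durations}$ $\\
Let $K$ be a stable family with $K_\xi\subset K^0_\xi$ for all $\xi$. For each $h\in\Theta$ choose a scheme $\Psi[h]$ of duration $h$ preserving $K$. Given $N$ and durations $h_1>\dots>h_N$, let $a_i=1/(N-i+1)$ and define, by backward induction,
\begin{equation}\label{mix}
\Phi_N=\Psi[h_N],\qquad \Phi_i=(1-a_i)\,\Phi_{i+1}^{\,h_i/h_{i+1}}+a_i\,\Psi[h_i]\quad(i<N).
\end{equation}
Thus $\Phi_i$ interpolates between a single stage of duration $h_i$ and a succession of shorter stages with the same total length. For $t\in\Theta$ with $t\ge h_1$, let
$$
W_t=\Phi_1^{\,t/h_1}.
$$
By Proposition \ref{oper}, $\Phi_i$ and $W_t$ are schemes preserving $K$, of durations $h_i$ and $t$. The weights are chosen so that
\begin{equation}\label{weights}
a_i\prod_{j<i}(1-a_j)=\frac1N\qquad(1\le i\le N).
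\end{equation}

\begin{lem}\label{infl}
Fix $\xi$, $z\in K_\xi$ and $t\in\Theta$, and let $F=(W_t)_\xi\, z$, viewed as a function of $(h_1,\dots,h_N)$. For each $i$ there is an $E$-valued function $F_i$, not depending on $h_i$, such that $\|F-F_i\|\le2L_\xi t/N$.
\end{lem}

\begin{proof}
We omit the index $\xi$ and set $h_0=t$. Fix $i$. Let $\widehat\Phi_i=\Phi_{i+1}^{\,h_i/h_{i+1}}$ if $i<N$, and $\widehat\Phi_i=S_{h_N}$ if $i=N$. Continue with the rule of \eqref{mix}:
$$
\widehat\Phi_j=(1-a_j)\,\widehat\Phi_{j+1}^{\,h_j/h_{j+1}}+a_j\Psi[h_j]\quad(1\le j<i),\qquad F_i=\widehat\Phi_1^{\,h_0/h_1}z .
$$
All the $\widehat\Phi_j$ are nonexpansive maps from $E$ to $E$. The duration $h_i$ enters $F_i$ only through $\widehat\Phi_i^{\,h_{i-1}/h_i}$. This map equals $\Phi_{i+1}^{\,h_{i-1}/h_{i+1}}$ if $i<N$, and $S_{h_{N-1}}$ if $i=N$. So $F_i$ does not depend on $h_i$.

For $j\le i$ let $\delta_j=h_j^{-1}\sup_{u\in K}\|\Phi_ju-\widehat\Phi_ju\|$. If $i<N$, $\Phi_i-\widehat\Phi_i$ is $a_i$ times the difference of two schemes of duration $h_i$, and \eqref{L} gives $\delta_i\le2La_i$. This also holds for $i=N$, by \eqref{L} and $a_N=1$.

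Since $\Phi_j$ maps $K$ into $K$ and $\widehat\Phi_j$ is nonexpansive, induction on $n$ gives
$$
\|\Phi_j^nu-\widehat\Phi_j^nu\|\le n\,h_j\,\delta_j\qquad\forall u\in K .
$$
Hence $\delta_j\le(1-a_j)\delta_{j+1}$ for $j<i$, and $\|F-F_i\|\le t\delta_1$. We conclude by \eqref{weights}.
\end{proof}

\subsection{Shrinking a stable family}$ $\\
The bound in Lemma \ref{infl} is proportional to $t$, and the integer $N(\eps)$ does not depend on $\xi$, $z$ or $t$. This allows the discounting to absorb the error made in taking weak limits.

\begin{pro}\label{shrink}
Let $K$ be a stable family with $K_\xi\subset K^0_\xi$ for all $\xi$, and let $\eps>0$. There is a stable family $K'$ such that, for all $\xi=(x,\lambda)$,
$$
K'_\xi\subset K_\xi\qquad\text{and}\qquad\diam K'_\xi\le4\eps L_\xi(1+1/\lambda).
$$
\end{pro}

\begin{proof}
Perform the construction \eqref{mix} with $N=N(\eps)$. For $t\in\Theta$ let $\overline W_t=\Lim W_t$, the limit being pointwise and weak. It is a scheme of duration $t$ preserving $K$.

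Now fix $\xi$ and omit it from the notation. By Lemma \ref{infl} and Proposition \ref{conc},
\begin{equation}\label{near}
\Lim\|W_tz-\overline W_tz\|\le2\eps Lt\qquad\forall z\in K,\ \forall t\in\Theta .
\end{equation}
Let $y=y(h_1,\dots,h_N)\in K$ be the fixed point of the strict contraction $\Phi_1$. It is fixed by $W_t$ for every $t\ge h_1$ in $\Theta$. The function
$$
f(z)=\Lim\|z-y\|
$$
is convex and continuous, does not depend on $t$, and satisfies $\|z-z'\|\le f(z)+f(z')$.

Put $R=2\eps L(1+1/\lambda)$. For $t\le1$ one has $1-e^{-\lambda t}\ge\lambda t/(1+\lambda)$, so that $2\eps Lt\le(1-e^{-\lambda t})R$. By \eqref{near} and \eqref{a}, for $z\in K$ and $t\in\Theta$,
$$
f(\overline W_tz)\le\Lim\|\overline W_tz-W_tz\|+\Lim\|W_tz-W_ty\|\le(1-e^{-\lambda t})R+e^{-\lambda t}f(z).
$$
Thus the closed convex set $K'=\{z\in K: f(z)\le R\}$ is invariant under every $\overline W_t$. By the same inequality it contains the fixed point of $\overline W_1$ in $K$, so it is nonempty. Its diameter is at most $2R$. As the schemes $\overline W_t$ were defined before $\xi$ was fixed, the family $K'$ is stable.
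\end{proof}

\subsection{Vanishing duration}$ $\\
We now obtain discounted values that do not depend on the stage duration.

\begin{pro}\label{value}
There are points $w_\xi\in K^0_\xi\cap C$ and, for each $h\in\Theta$, a scheme $\Psi$ of duration $h$ such that $\Psi_\xi w_\xi=w_\xi$ for all $\xi$.
\end{pro}

\begin{proof}
Starting from $K^0$, apply Proposition \ref{shrink} successively with $\eps=1,\frac12,\frac13,\dots$. This gives stable families $K^n$ such that, for each $\xi$, the closed sets $K^n_\xi$ decrease and their diameters tend to $0$. Let $w_\xi$ be their unique common point.

Given $h$, choose for each $n$ a scheme of duration $h$ preserving $K^n$, and let $\Psi$ be a pointwise weak cluster point of this sequence. Then $\Psi_\xi w_\xi$ belongs to every $K^n_\xi$, hence equals $w_\xi$. Finally \eqref{L} gives $\|w_\xi-S_hw_\xi\|\le L_\xi h$ for all $h\in\Theta$. Letting $h\to0$ we get $w_\xi=Pw_\xi\in C$.
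\end{proof}

These values can be compared with one another, and with the orbits of $S$.

\begin{pro}\label{ineq}
For all parameters $\xi=(x,\lambda)$ and $\xi'=(x',\lambda')$, all $z\in C$ and all $t\ge0$,
\begin{align}
\lambda'\|w_\xi-w_{\xi'}\|&\le\|g_\xi(w_\xi)-g_{\xi'}(w_\xi)\|,\label{I}\\
\|S_tw_\xi-w_\xi\|&\le t\,\|g_\xi(w_\xi)\|,\label{II}\\
\|S_tz-w_\xi\|&\le e^{-\lambda t}\|z-w_\xi\|+\int_0^t\lambda e^{-\lambda(t-s)}\|S_sz-x\|\,ds.\label{III}
\end{align}
\end{pro}

\begin{proof}
Let $h\in\Theta$ and let $\Psi$ be given by Proposition \ref{value}. By \eqref{a},
$$
(1-e^{-\lambda'h})\|w_\xi-w_{\xi'}\|\le\|\Psi_\xi w_\xi-\Psi_{\xi'}w_\xi\| .
$$
Apply \eqref{c}, divide by $h$ and let $h\to0$. Since $w_\xi\in C$, this gives \eqref{I}.

By \eqref{b} and nonexpansiveness, $\|S_{nh}w_\xi-w_\xi\|\le nh\,[g_\xi](h,w_\xi)$. Letting $h\to0$ and $nh\to t$ gives \eqref{II}.

For $u\in C$, inequalities \eqref{a} and \eqref{b} yield
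$$
\|S_hu-w_\xi\|\le\|S_hu-\Psi_\xi u\|+\|\Psi_\xi u-\Psi_\xi w_\xi\|\le\lambda h\|u-x\|+o(h)+e^{-\lambda h}\|u-w_\xi\| .
$$
Take $u=S_tz$. We find that the continuous function
$$
t\mapsto e^{\lambda t}\|S_tz-w_\xi\|-\int_0^t\lambda e^{\lambda s}\|S_sz-x\|\,ds
$$
has a nonpositive lower right Dini derivative at every point. It is therefore nonincreasing, which proves \eqref{III}.
\end{proof}

\section{The generator}

\subsection{Accretivity}$ $\\
Define
$$
A=\big\{\,(w_\xi,\ \lambda(x-w_\xi))\ :\ \xi=(x,\lambda)\in E\times(0,+\infty)\,\big\}.
$$

\begin{pro}\label{accr}
The operator $A$ is accretive and $\overline{D(A)}=C$. For all $r>0$, one has $E\subset R(Id+rA)$ and $J_rx=w_{(x,1/r)}$ for $x\in E$.
\end{pro}

\begin{proof}
Let $(w,v)$ and $(w',v')$ be the elements of $A$ given by $\xi$ and $\xi'=(x',\lambda')$. For $0<r\le1/\lambda'$, the point $w'+rv'$ lies on the segment $[w',x']\subset E$. So $\zeta=(w'+rv',1/r)$ is a parameter, and $g_\zeta(w')=v'=g_{\xi'}(w')$. Inequality \eqref{I} for the pair $(\xi',\zeta)$ shows that $w_\zeta=w'$. For the pair $(\xi,\zeta)$ it then reads
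$$
\|w-w'\|\le r\|v-g_\zeta(w)\|=\|w-w'+r(v-v')\| .
$$
The right hand side is convex in $r$, with equality at $r=0$. Hence the inequality holds for all $r>0$ and $A$ is accretive.

For $\xi=(x,1/r)$ one has $x=w_\xi+rg_\xi(w_\xi)$, which gives the range condition and the formula for $J_r$. Finally $D(A)\subset C$ by Proposition \ref{value}, and for $x\in C$ Proposition \ref{init} gives
$$
\|J_rx-x\|\le4\max_{0\le s\le r}\|S_sx-x\|,
$$
which tends to $0$ with $r$.
\end{proof}

\subsection{Finite length}$ $\\
It remains to compare the iterates of $J_r$ with the semigroup. The estimate has the same form as the Chernoff bound used in \cite[Section 4]{SV}.

\begin{pro}\label{cher}
For $(z,v)\in A$, $r>0$, $n\ge0$ and $t\ge0$,
$$
\|S_tz-J_r^nz\|\le\|v\|\sqrt{(nr-t)^2+rt}\,.
$$
\end{pro}

\begin{proof}
Let $\lambda=1/r$, $\varphi_n(t)=\|S_tz-J_r^nz\|$ and $q_n(t)=(nr-t)^2+rt$. By \eqref{II}, $\varphi_0\le\|v\|\sqrt{q_0}$. By \eqref{J}, $\varphi_n(0)\le nr\|v\|$. For $n\ge1$, inequality \eqref{III} with $x=J_r^{n-1}z$ gives
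$$
\varphi_n(t)\le e^{-\lambda t}\,nr\|v\|+\int_0^t\lambda e^{-\lambda(t-s)}\varphi_{n-1}(s)\,ds .
$$
On the other hand $q_n'=\lambda(q_{n-1}-q_n)$, so that
$$
q_n(t)=e^{-\lambda t}(nr)^2+\int_0^t\lambda e^{-\lambda(t-s)}q_{n-1}(s)\,ds .
$$
The weights in these two formulas have total mass one. By concavity of the square root, $\varphi_{n-1}\le\|v\|\sqrt{q_{n-1}}$ implies $\varphi_n\le\|v\|\sqrt{q_n}$.
\end{proof}

In particular $\|S_tz-J^{\,n}_{t/n}z\|\le\|v\|\,t/\sqrt n$. All the maps involved are nonexpansive and $D(A)$ is dense in $C$, so $J^{\,n}_{t/n}z\to S_tz$ for every $z\in C$. Together with Proposition \ref{accr}, this proves that i) implies ii) in Theorem \ref{main}.

\section{Domains}

\subsection{Nonexpansive retracts}$ $\\
The converse implication follows from another mixture of durations.

\begin{pro}\label{retr}
Let $A$ be accretive, with $D(A)\subset E\subset R(Id+rA)$ for all $r>0$. Then $C=\overline{D(A)}$ is a nonexpansive retract of $E$.
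\end{pro}

\begin{proof}
Let $N=N(1/4)$. For $x\in E$ and $(h_1,\dots,h_N)\in\Theta^N$ define
$$
y_0=x,\qquad y_i=J_{h_i}\Big(\big(1-\tfrac1i\big)y_{i-1}+\tfrac1i\,x\Big)\in C\quad(1\le i\le N).
$$
By \eqref{J} these points remain in a bounded set as the durations vary. The formula $Qx=\Lim y_N$ defines a nonexpansive map from $E$ to $E$.

Let $z\in C$ and $d=\|x-z\|$. Since $J_hz\to z$, induction on $i$ gives $\Lim\|y_i-z\|\le d$. Hence $\Lim\|y_i-x\|\le2d$ and $\|Qx-x\|\le2d$. For $i\ge2$,
$$
\|y_i-y_{i-1}\|\le\tfrac1i\|x-y_{i-1}\|+\|J_{h_i}y_{i-1}-y_{i-1}\| .
$$
The last term tends to $0$ as $h_i\to0$ with $h_1,\dots,h_{i-1}$ fixed, because $y_{i-1}\in C$. So $\Lim\|y_i-y_{i-1}\|\le2d/i$, and this holds for $i=1$ as well.

Let $F_i$ be the final point obtained when step $i$ is skipped, that is, when $y_i$ is replaced by $y_{i-1}$. It does not depend on $h_i$, and
$$
\Lim\|y_N-F_i\|\le\frac{2d}{i}\prod_{j=i+1}^N\Big(1-\frac1j\Big)=\frac{2d}N .
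$$
Proposition \ref{conc} gives $\dist(Qx,C)\le\Lim\|y_N-Qx\|\le d/2$. Taking the infimum over $z\in C$,
$$
\dist(Qx,C)\le\tfrac12\dist(x,C),\qquad\|Qx-x\|\le2\dist(x,C).
$$
Consequently $Q$ fixes the points of $C$, and $Q^nx$ converges in norm to a point of $C$ for each $x\in E$. The limit map is a nonexpansive retraction.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{The infinitesimal generator}

\begin{proof}[Proof of Corollary \ref{cor}]
Statements a) and b) are Theorem \ref{main} with $E=C$ and $E=X$.

For c), recall that a Lipschitz map from an interval to a reflexive space is differentiable almost everywhere. By \eqref{II}, the orbit of each $z\in D(A)$ is Lipschitz. Hence $S_tz$ lies in the domain of the infinitesimal generator $B$ for almost all $t$, and $D(B)$ is dense in $\overline{D(A)}=C$.

Let $S'$ be a semigroup on $C$ with the same infinitesimal generator, and let $z\in D(B)$. Since $\|S_tz-z\|\le n\|S_{t/n}z-z\|\to t\|Bz\|$, the orbit of $z$ under $S$ is Lipschitz, and similarly under $S'$. For almost all $t$ the point $u=S'_tz$ belongs to $D(B)$, and then
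$$
\|S_{t+h}z-S'_{t+h}z\|\le\|S_tz-u\|+\|S_hu-S'_hu\|=\|S_tz-S'_tz\|+o(h).
$$
So the Lipschitz function $t\mapsto\|S_tz-S'_tz\|$ is nonincreasing, hence zero. By density $S=S'$.
\end{proof}

\section{Extensions and final comments}

\subsection{Beyond superreflexive spaces}$ $\\
The proof of Corollary \ref{cor} applies to every reflexive space with an equivalent asymptotically uniformly smooth norm, for example to $(\bigoplus_n\ell_1^n)_{\ell_2}$ with any equivalent norm. Theorem \ref{main} also provides a generator for every semigroup on a weakly compact convex subset of $c_0$, again for any equivalent norm.

\subsection{Relation to earlier work}$ $\\
Corollary \ref{cor} contains the existence statements of \cite{Ko} and \cite{Ba} for nonexpansive semigroups, and the finite dimensional case. Assumption (H) and the assumption of Reich \cite{R2} are not comparable. The smooth theory gives more than existence, namely convergence of the discounted fixed points and uniqueness of the $m$-accretive generator. Both can fail for nonsmooth norms in finite dimension \cite{CL1,CL2}, so a selection such as that of Section 5 cannot be avoided.

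Several ingredients are borrowed. The discounted one stage operators, their interpolation and the telescoping of errors follow \cite{SV}, and Section 4 follows \cite{KR}. Weakly compact convex families of nonexpansive maps were used by Bruck \cite{Br} to construct retractions. Invariant sublevel sets of an asymptotic distance are standard in metric fixed point theory, and \eqref{III} is a form of B\'enilan's integral inequality \cite{Be}. Nested averages of resolvents of increasing accuracy also appear in the recent proof \cite{OA} that reflexive spaces have the fixed point property. That proof rests on the Goebel--Karlovitz lemma; we use neither the lemma nor the result.

\subsection{General reflexive spaces}$ $\\
We do not know whether Corollary \ref{cor} holds in every reflexive space. Proposition \ref{shrink} needs a single number $N$ of durations that works for all lengths $t$ and all starting points $z$. Asymptotic smoothness serves only to provide this uniformity, through Proposition \ref{conc}.

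\end{document}
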